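\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs,enumitem}
\usepackage[centering,top=3cm,bottom=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ch}{\mathfrak{c}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\theoremstyle{plain}
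\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1.} \emph{#2}\par\smallskip}
\numberwithin{equation}{section}

\title[Almost exponential mixing without the CLT]{Almost exponential mixing does not imply the central limit theorem for volume-preserving diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every odd integer $R\ge3$ we construct a $\calC^\infty$ volume-preserving diffeomorphism of a closed manifold which is mixing of order $R$ at the rate $\exp(-n^{1-o(1)})$ for all H\"older observables, and which has a smooth observable violating the central limit theorem. At order $R+1$ it has no stretched exponential rate of mixing. Exponential decay of correlations has recently been shown to imply the central limit theorem for an invariant volume. Our example shows that no rate $\exp(-n^\beta)$ with $\beta<1$ does so, even when it is assumed up to an arbitrary finite order.
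\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider a diffeomorphism $T$ of a closed Riemannian manifold $M$ with an invariant probability $\mu$. A function $f:M\to\R$ of mean zero satisfies the \emph{central limit theorem} (CLT) if the law of
$$
\frac{S_nf}{\sqrt n},\quad\text{where}\quad S_nf:=\sum_{t=0}^{n-1}f\circ T^t,
$$
tends to a centred, possibly degenerate, Gaussian law. We say that $(T,\mu)$ is \emph{mixing of order $s$ at rate $\varrho(n)$} if for each $0<\gamma\le1$ there is $C>0$ such that
\begin{equation}\label{eq:mixing}
\Bigl|\mu\Bigl(\prod_{i=1}^sf_i\circ T^{t_i}\Bigr)-\prod_{i=1}^s\mu(f_i)\Bigr|\le C\varrho\bigl(\min_{i<s}(t_{i+1}-t_i)\bigr)\prod_{i=1}^s\norm{f_i}_{\calC^\gamma}
\end{equation}
whenever $f_1,\dots,f_s$ are $\gamma$-H\"older and $t_1<\dots<t_s$. This implies the same property at every lower order.

Which estimates of this kind force the CLT? For a general invariant measure, exponential rates at all orders are enough \cite{BG}. Exponential rates at finitely many orders are not enough, even for physical measures \cite{BC} or for unique equilibrium states \cite{CastroEq}. The measures in those counterexamples are singular, whereas the question was originally asked for an invariant volume \cite[Appendix C]{DDKN}. In that setting the answer changes: as reported in \cite[Section 1]{MO}, Castro \cite{CastroSRB} has proved that exponential mixing implies the CLT for SRB measures, and these include every exponentially mixing invariant volume.

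One might then expect that, for volume, a much slower rate is already enough. In the classical criteria summability is all that is needed. We show that this expectation is wrong, even for rates very close to exponential. Put
$$
\lambda(n):=n\exp\bigl(-(\log n)^{2/3}\bigr),
$$
so that $\lambda(n)/n^\beta\to\infty$ for every $\beta<1$.

\begin{maintheorem}\label{thm:A}
There is a closed connected Riemannian manifold $M$, with normalised volume $\mu$, such that for every odd integer $R\ge3$ there are a $\mu$-preserving $\calC^\infty$ diffeomorphism $T:M\to M$ and a function $f\in\calC^\infty(M,\R)$ of mean zero with the following properties.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item\label{A:mix} $(T,\mu)$ is mixing of order $R$ at rate $e^{-\lambda(n)}$.
\item\label{A:nomix} There is no $\beta>0$ for which $(T,\mu)$ is mixing of order $R+1$ at rate $e^{-n^\beta}$.
\item\label{A:clt} The laws of $S_nf/\sqrt n$ under $\mu$ do not converge, and they have a non-Gaussian weak subsequential limit.
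\item\label{A:ent} $T$ has zero topological entropy.
\end{enumerate}
\end{maintheorem}

The proof is completed in Section~\ref{sec:clt}. On the stretched exponential scale, the theorem locates the threshold for the CLT exactly.

\begin{corollary}\label{cor:sharp}
Let $R\ge2$ and $0<\beta<1$. Mixing of order $R$ at rate $e^{-n^\beta}$ does not imply the CLT for smooth observables of $\calC^\infty$ volume-preserving diffeomorphisms.
\end{corollary}

This follows from Theorem~\ref{thm:A} applied to an odd integer larger than $R$. For $\beta=1$ the implication holds by the theorem of Castro quoted above, which is not used in our proofs.

\begin{remark}
The product of $T$ with a hyperbolic toral automorphism has positive entropy and still satisfies \ref{A:mix}--\ref{A:clt}. In two respects Theorem~\ref{thm:A} is weaker than the results of \cite{BC,CastroEq} for singular measures. It concerns one particular manifold, of large dimension, and it does not exclude Gaussian limits along other subsequences. We do not know whether the CLT can fail at every subexponential rate.
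\end{remark}

\subsection{Rates of mixing for smooth measures}
Summable decay of correlations gives the CLT when it comes with additional structure, such as a martingale approximation \cite{Gordin,Liverani} or a Young tower \cite{Young99}. Dolgopyat, Dong, Kanigowski and N\'andori \cite{DDKN} studied systematically which statistical properties of a smooth measure imply which others. Dolgopyat, Kanigowski and Rodriguez Hertz \cite{DKRH} proved that an exponentially mixing smooth measure has a positive Lyapunov exponent and is Bernoulli. They asked whether a stretched exponential rate would be enough for the latter. By \ref{A:ent}, it is not. Maldonado and O'Hare \cite{MO} passed from exponential mixing to exponential mixing of all orders under a tail assumption on Pesin sets. In the other direction, the CLT can hold in zero entropy \cite{DDKN,CS}. We know of no earlier volume-preserving diffeomorphism which violates the CLT although the correlations of all its H\"older observables are summable.

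\subsection{Finite-order independence}
Signs which are uniformly distributed subject to a condition on their product are independent in every proper subfamily. This is the source of the counterexamples to the CLT of Pruss \cite{Pruss} and of Bradley and Pruss \cite{BP}. Bassols Cornudella and Castro \cite{BC} combined dependence of this kind, placed on nested blocks, with exponential mixing of finite order. We use the same probabilistic mechanism. The difficulty here is that the measure is prescribed. In \cite{BC,CastroEq} the process is placed on a horseshoe, while we have to produce it from a set of full volume.

\subsection{Approximation by conjugation}
Our map is a limit of conjugates of an isometry, as in the method of Anosov and Katok \cite{AK,FK}. That method usually obtains convergence from Liouville approximations, which produces very slow dynamics. Here the isometry is fixed and Diophantine, and convergence comes from hyperbolic contraction inside the conjugacies. The underlying observation is that a tiny perturbation inserted between two hyperbolic products which cancel has a large effect. It is familiar from the study of Lyapunov exponents of cocycles \cite{BV,WY}. Two further devices come from computer science. One is the alternating randomisation of two halves of a state, as in Feistel networks \cite{LR}. The other is the use of a commutator to compute with an auxiliary register of unknown content \cite{Barrington,BOC}.

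\subsection{Strategy}
The manifold is $M=N^8$, where $N$ is a compact homogeneous space with several commuting actions of $\SL_2(\R)$ and a commuting circle action. We call the eight factors \emph{registers}. An isometry $U$ rotates the first six, and
$$
T=\lim_{k\to\infty}H_kUH_k^{-1},\qquad H_{k+1}=H_kP_kW_{k+1}.
$$
Level $k$ has a spatial frequency $e^{m_k}$, a contraction factor $e^{-km_k}$ and a time scale $\ell_k=m_k^{1+o(1)}$. The construction has three parts.
\begin{itemize}[leftmargin=*]
\item The map $W_k$ creates \emph{windows}. These are disjoint open sets, each met by every $U$-orbit within time $\ell_k$, on each of which one unipotent direction is contracted by $e^{-km_k}$. A shear in that direction, supported in the window and of size and frequency $e^{O(m_k)}$, becomes small in every $\calC^r$ norm after conjugation. Such shears are enough to build both $P_k$ and the deeper windows of $W_{k+1}$.
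\item For even $k$, the map $P_k$ multiplies five registers by random matrices, selected by the other three. The two triples of rotating registers exchange roles at the next even level. Hence two consecutive even levels make distant times nearly independent, with error $e^{-cm_k}$.
\item At a sparse set of odd levels, $P_k$ changes the sign of $f$ on $R+1$ long blocks of time. Any $R$ of the signs are independent, so mixing of order $R$ is unaffected. Their product is tied to the product of the block sums, which shifts the moment of order $R+1$ of $S_nf/\sqrt n$ by a fixed amount.
\end{itemize}

\subsection{Organisation}
Section~\ref{sec:prelim} introduces the manifold, the notation and the towers. Section~\ref{sec:windows} constructs the maps $W_k$, and Section~\ref{sec:T} constructs the maps $P_k$ and proves convergence. Section~\ref{sec:mixing} shows that the limit is almost surely mixing of order $R$. Section~\ref{sec:moments} bounds moments of Birkhoff sums. Section~\ref{sec:clt} chooses the constraints on the signs and proves Theorem~\ref{thm:A}.

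\section{The manifold, notation and towers}\label{sec:prelim}

We fix an odd integer $R\ge3$ and put $p:=R+1$.

\subsection{The space \texorpdfstring{$N$}{N}}
Let $\Gamma$ be a torsion-free cocompact lattice in $\SL_{14}(\R)$ (see \cite{Borel}), and let $N:=\Gamma\backslash\SL_{14}(\R)$. We give $N$ the metric induced by a left-invariant metric which is also right-invariant under $\mathrm{SO}(14)$. Then $\mathrm{SO}(14)$ acts freely and isometrically on $N$. We write $\mu$ for the Haar probability on $N$ and on its powers.

Consider the seven diagonal $2\times2$ blocks. The first six give commuting copies $G_\ch$ of $\SL_2(\R)$, which we index by $\ch\in\{1,2,3\}\times\{0,1\}$ and call \emph{channels}. Let $\bG$ be their product, let $z_\ch:=-I\in G_\ch$, and let $Z$ be the finite group generated by the $z_\ch$. Let $\kappa_\vartheta$ be the rotation by $2\pi\vartheta$ in the seventh block, and put $\kappa:=\kappa_\alpha$ with $\alpha:=(\sqrt5-1)/2$. Thus $\kappa$ commutes with $\bG$, and $\dist(t\alpha,\Z)\ge c/|t|$ for integers $t\ne0$.

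Write $e_+(s):=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$ and $e_-(s):=\left(\begin{smallmatrix}1&0\\s&1\end{smallmatrix}\right)$. For every $g\in\SL_2(\R)$ we fix a factorisation
\begin{equation}\label{eq:four}
g=e_+(s_1)e_-(s_2)e_+(s_3)e_-(s_4)\quad\text{with}\quad|s_i|\le C\norm g^2 .
\end{equation}
To find one, choose $s_4\in\{0,1\}$ so that $g':=ge_-(-s_4)$ has $|g'_{21}|\ge1/(3\norm g)$. Then take $s_2=g'_{21}$, $s_1=(g'_{11}-1)/s_2$ and $s_3=(g'_{22}-1)/s_2$.

\begin{lemma}\label{lem:gap}
Let $\nu$ be the uniform probability on the four matrices $e_\pm(2)^{\pm1}$ of a channel. The operator $F\mapsto\int F(\cdot\,g)\,d\nu(g)$ has norm at most $\sqrt3/2$ on the space $L^2_0(N)$ of functions of mean zero.
\end{lemma}

\begin{proof}
The matrix entries in the two rows of the channel and in the last column form a subgroup $\R^2$, on which $G_\ch$ acts in the standard way. By Moore's theorem \cite{Moore} this subgroup has no nonzero invariant vector in $L^2_0(N)$. A unitary representation of $\SL_2(\R)\ltimes\R^2$ without $\R^2$-invariant vectors is, on $\SL_2(\R)$, weakly contained in the regular representation \cite[Chapter V, \S3]{HT}. The matrices $e_\pm(2)$ freely generate a discrete subgroup, so $\nu$ has norm $\sqrt3/2$ in the regular representation \cite{Kesten}.
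\end{proof}

\begin{lemma}\label{lem:return}
For all integers $t\ne0$, all $g\in\bG$ and all $\varepsilon>0$,
$$
\mu\{y\in N\ ;\ d(y\kappa^tg,y)\le\varepsilon\}\le C|t|\varepsilon .
$$
\end{lemma}

\begin{proof}
We may assume that $\varepsilon$ is small. Let $\xi$ be the matrix $\operatorname{diag}(1,-1)$ in the seventh block, and let $\xi':=\kappa^{-t}\xi\kappa^t$. Both commute with $g$, they have the same norm, and $|\xi-\xi'|\ge c/|t|$. Suppose that $y\kappa^tg=y\delta$ with $d(\delta,I)\le\varepsilon$. Then $y_s:=y\exp(s\xi)$ satisfies
$$
y_s\kappa^tg=y_s\exp(-s\xi)\,\delta\exp(s\xi').
$$
For $|s|\le s_0$, with $s_0$ a small constant, the last three factors form an element within the injectivity radius, at distance at least $c|s|/|t|-C\varepsilon$ from $I$. So the set in the statement meets every segment $\{y'\exp(s\xi)\ ;\ 0\le s\le s_0\}$ in a set of parameters of diameter at most $C|t|\varepsilon$. Integrating over $y'$ proves the lemma.
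\end{proof}

\subsection{Notation}
\begin{enumerate}[label=\textup{(N\arabic*)},leftmargin=*]
\item \emph{Registers.} Let $M:=N^8$. The registers $1,\dots,6$ form the \emph{base} $X:=N^6$, and we write $y=(y_1,\dots,y_8)=(x,u,v)$ with $x\in X$. The isometry $U$ multiplies each base register on the right by $\kappa$ and fixes $u$ and $v$. We also write $U$ for its action on $X$ or on one base register. For a set $J$ of registers, $\mu_J(F)$ is the integral of $F$ over the registers in $J$.

\item \emph{Scales.} We put
$$
m_k:=2^{k^2},\quad D_k:=km_k,\quad\ell_k:=(k!)^{12}m_k,\quad h_k:=k^2\ell_k,\quad\tau_k:=k^3\ell_k .
$$
Then
\begin{equation}\label{eq:scales}
D_{k-1}/m_k\to0\quad\text{and}\quad\tau_{k+4}\le m_ke^{Ck\log k}.
\end{equation}
Only levels $k\ge k_0-1$ are used, where $k_0$ is a large even integer depending on $R$. Constants $C,c,C_r$ may change from line to line. They depend only on $R$ and $r$, and from Section~\ref{sec:mixing} on also on $k_0$.

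\item \emph{Norms.} Derivatives are taken in a fixed frame of left-invariant vector fields. Functions $s$ attached to level $k$ are \emph{$k$-tame} if $\norm s_{\calC^r}\le e^{C_rm_k}$ for every $r$. For a smooth map $\Phi$, let $|\Phi|_r$ be the least $a\ge1$ such that the derivatives of order $i$ of the entries of $D\Phi$ are bounded by $a^{i+1}$ for all $i<r$. The chain rule gives $|\Phi\Psi|_r\le C_r|\Phi|_r|\Psi|_r$. Also $|U^t|_r\le C_r$ for all $t$.

\item \emph{Shears.} A \emph{type} is a triple $\theta=(j,\ch,\pm)$ consisting of a register, a channel and a sign. If $s\in\calC^\infty(M)$ does not depend on $y_j$, the \emph{shear} $E_\theta(s)$ replaces $y_j$ by $y_je_\pm(s(y))$, with $e_\pm$ taken in $G_\ch$. It preserves $\mu$, and
\begin{equation}\label{eq:shear}
E_\theta(s)E_\theta(s')=E_\theta(s+s'),\qquad U^{-t}E_\theta(s)U^t=E_\theta(s\circ U^t).
\end{equation}
Since $\operatorname{Ad}e_\pm(s)$ is polynomial in $s$, we have $|E_\theta(s)|_r\le e^{C_rm_k}$ when $s$ is $k$-tame.

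\item\label{not:cells} \emph{Cells.} Subdividing a smooth triangulation, we can partition a closed $d$-manifold into at most $C\delta^{-d}$ \emph{cells} of diameter at most $\delta$, so that the $\varepsilon$-neighbourhood of their boundaries has measure at most $C\varepsilon/\delta$. A \emph{smoothed indicator} of a set $V$ at scale $\varepsilon$ is a smooth function $\widetilde\1_V$ with values in $[0,1]$, supported in the interior of $V$, equal to $1$ at the points of $V$ at distance at least $\varepsilon$ from $\partial V$, and of $\calC^r$ norm at most $C_r\varepsilon^{-r}$. It is obtained by convolution.
\end{enumerate}

\subsection{Towers}
A \emph{tower} is a disjoint union $Q=\bigcup_{0\le i<h_Q}U^i\underline Q$. The points of $U^i\underline Q$ are on \emph{floor} $i$.

\begin{lemma}\label{lem:towers}
For each level $k$, each of the spaces $N$ and $X$ can be partitioned into at most $e^{Cm_k}$ towers $Q$ with
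$$
h_k\le h_Q\le4h_k,\qquad\operatorname{diam}\underline Q\le e^{-m_k},\qquad\mu(Q)\le e^{-m_k/2}.
$$
There are $k$-tame smoothed indicators $\widetilde\1_{\underline Q}$ for which the \emph{defective set}, formed by the points $U^iy$ with $y\in\underline Q$, $0\le i<h_Q$ and $\widetilde\1_{\underline Q}(y)\ne1$, has measure at most $e^{-m_k}$.
\end{lemma}

\begin{proof}
For the rotation by $\alpha$, the circle is the union of two towers over intervals, whose heights can be any two consecutive Fibonacci numbers. Choose them in $[h_k,4h_k]$. The map $U$ belongs to a free circle action. Triangulate the quotient once and for all, and trivialise the action over each simplex. This partitions the space into two towers. Cut their bottom floors by cells of diameter $e^{-m_k}$, and smooth the pieces at scale $e^{-3m_k}$. The defective set has measure at most $Ch_ke^{-2m_k}$, and $\mu(Q)\le Ch_ke^{-m_k}$.
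\end{proof}

Let $I$ be an interval of floors of a level-$k$ tower $Q$. Its \emph{core} $I^\circ$ consists of the floors at distance at least $3k\ell_k$ from $\Z\setminus I$. We define a $k$-tame function $\chi_{Q,I}$, equal to zero outside the floors in $I$, by
$$
\chi_{Q,I}(U^iy):=\widetilde\1_{\underline Q}(y)\min\Bigl\{1,\Bigl(\frac{\dist(i,\Z\setminus I)}{k\ell_k}-1\Bigr)^+\Bigr\}\quad\text{for }y\in\underline Q,\ i\in I .
$$
It changes by at most $2/k$ in $\ell_k+1$ steps. It equals $1$ at every non-defective point with floor in $I^\circ$, and at the next $\ell_k$ iterates of that point. When $I$ contains all the floors we write $\chi_Q$.

\section{Windows and programs}\label{sec:windows}

\subsection{Windows}
A window for a register must be defined in terms of the other registers, and different windows must be disjoint. We obtain both properties from slowly varying functions on three registers.

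\begin{lemma}\label{lem:slow}
For every large real $\ell$ there is $\zeta_\ell\in\calC^\infty(N)$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $\norm{\zeta_\ell}_{\calC^r}\le C_r\ell^r$ and $|\zeta_\ell\circ U-\zeta_\ell|\le C/\ell$.
\item On every segment $\{U^ty\ ;\ 0\le t\le\ell\}$ the function $\zeta_\ell$ takes a negative value and a value larger than $1$.
\item $\mu(|\zeta_\ell-a|<\varepsilon)\to0$ as $\varepsilon\to0$, uniformly in $\ell$ and $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose smooth circle-invariant functions $r_1,\dots,r_e$ with $\sum r_i^2=1$, each supported in an invariant open set which carries a smooth angle coordinate $\vartheta_i\in\R/\Z$. Choose a Fibonacci number $q\le C\ell$ with $1/\ell\le\dist(q\alpha,\Z)\le2/\ell$, and put
$$
\zeta_\ell:=C_0\sum_{i=1}^er_i\cos(2\pi iq\vartheta_i).
$$
This gives (i). We have $\zeta_\ell(y\kappa_\vartheta)=\Phi_y(q\vartheta)$, where $\Phi_y$ belongs to the compact set of real trigonometric polynomials of degree at most $e$, mean zero and $L^2$ norm $C_0/\sqrt2$. These are nonconstant, and (iii) follows by compactness. If $C_0$ is large, each of them takes the values $-2$ and $2$. The points $tq\alpha$, $0\le t\le\ell$, are $2/\ell$-dense in the circle, which gives (ii).
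\end{proof}

Let $A_k:=\{1,2,3\}$ if $k\equiv0,1\pmod4$, and $A_k:=\{4,5,6\}$ otherwise. For even $k$ we thus have $A_{k+1}=A_k$ and $A_{k+2}\cap A_k=\emptyset$. Write $A_k=\{l_1,l_2,l_3\}$, with indices modulo $3$. Let $\theta=(j,\ch,\pm)$ be a type with $\ch=(a,\iota)$. Its \emph{timers} at level $k$ are the two elements of $A_k\setminus\{j\}$ if $j\in A_k$, and those of $A_k\setminus\{l_a\}$ otherwise.

Fix distinct numbers $a_\theta\in(0,1)$, one for each type. For $b\in\{1,2,3\}$ and $1\le q\le8$ define
$$
\delta^k_{\theta,l_b}(y):=k\bigl(\zeta_{\ell_k/k^{2b}}(y_{l_b})-a_\theta\bigr),\qquad
O^k_\theta(q):=\bigl\{|\delta^k_{\theta,l}|<q\text{ for both timers }l\bigr\}.
$$
Let $\chi^k_{\theta,q}$ be the product, over the two timers, of a fixed bump function of $\delta^k_{\theta,l}$. We choose it with values in $[0,1]$, equal to $1$ on $O^k_\theta(q)$ and supported in $O^k_\theta(q+1)$. Put $w^k_\theta:=\chi^k_{\theta,1}$. None of these objects depends on the register $j$.

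\begin{lemma}\label{lem:windows}
The windows have the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item\label{O:disj} The sets $O^k_\theta(8)$ of a given level are pairwise disjoint, and their measures tend to $0$ as $k\to\infty$.
\item\label{O:visit} Every segment $\{U^ty\ ;\ 0\le t\le\ell_k\}$ meets every $O^k_\theta(1)$.
\item\label{O:slow} For $|t|\le2\tau_k$ we have
$$
|\chi^{k+1}_{\theta,q}\circ U^t-\chi^{k+1}_{\theta,q}|\le Ck^{-2}4^{-k}\quad\text{and}\quad U^tO^{k+1}_\theta(q)\subset O^{k+1}_\theta(q+1).
$$
\item The functions $\chi^k_{\theta,q}$ and $\chi^{k+1}_{\theta,q}$ are $k$-tame.
\end{enumerate}
\end{lemma}

\begin{proof}
Two types always share a timer, and their numbers $a_\theta$ differ by more than $16/k$. With Lemma~\ref{lem:slow}(iii) this gives (i).

For (ii), let the timers be $l_b$ and $l_{b'}$ with $b<b'$. By Lemma~\ref{lem:slow}, within $\ell_k/k^{2b}$ steps we have $|\delta^k_{\theta,l_b}|<1/2$. During the following $\ell_k/k^{2b'}$ steps this function changes by at most $C/k$, and at one of these steps $|\delta^k_{\theta,l_{b'}}|<1$.

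In $2\tau_k$ steps each $\delta^{k+1}_{\theta,l}$ changes by at most $Ck^7\tau_k/\ell_{k+1}\le Ck^{-2}4^{-k}$, which gives (iii). Item (iv) follows from Lemma~\ref{lem:slow}(i) and \eqref{eq:scales}.
\end{proof}

A \emph{kick of level $k$} is a map $\prod_\theta E_\theta(s_\theta)$ in which each $s_\theta$ is $k$-tame and vanishes outside $O^k_\theta(2)$. The factors have disjoint supports, so they commute. By \eqref{eq:shear}, a product of at most $e^{Cm_k}$ kicks is a kick.

\subsection{Programs}
We now construct conjugacies which apply a word of shears gradually along an orbit, and which change $U$ only by a kick. For a function $\eta$ on $M$ and $w=w^k_\theta$, put
$$
\calA_\theta\eta:=\sum_{t=0}^{\ell_k}(w\eta)\circ U^t\prod_{0\le i<t}(1-w\circ U^i).
$$
This is the mean of $\eta$ at the point where an orbit stops, if it stops at each point with probability $w$. By Lemma~\ref{lem:windows}\ref{O:visit} it surely stops by time $\ell_k$. Hence $\calA_\theta\eta(y)$ is a convex combination of the values $\eta(U^ty)$, $0\le t\le\ell_k$, and
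\begin{equation}\label{eq:stop}
\calA_\theta\eta=w\eta+(1-w)(\calA_\theta\eta)\circ U .
\end{equation}
In particular $(\calA_\theta\eta)\circ U=\calA_\theta\eta$ outside $O^k_\theta(2)$. Since $0\le w\le1$ and $\ell_k\le e^{m_k}$, the Leibniz rule shows that $\calA_\theta$ preserves $k$-tameness.

Fix a smooth function $\eta_*:\R\to[0,1]$ which is $0$ on $(-\infty,\frac13]$ and $1$ on $[\frac23,\infty)$.

\begin{definition}\label{def:program}
A \emph{program of level $k$} consists of a word of $L\le e^{m_k}$ shears $E_{\theta_1}(s_1),\dots,E_{\theta_L}(s_L)$ and a \emph{progress function} $\chi:M\to[0,1]$. We require that $\chi$ and the $s_i$ are $k$-tame, that $s_i\circ U=s_i$, and that $\chi$ and the $w^k_{\theta_i}$ do not depend on any register moved by the word. The map of the program is
$$
\Phi:=E_{\theta_L}(s_L\xi_L)\circ\dots\circ E_{\theta_1}(s_1\xi_1),\quad\text{where}\quad\xi_i:=\calA_{\theta_i}\bigl(\eta_*(L\chi-i+1)\bigr).
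$$
The program is \emph{$t_0$-slow} if $|\chi\circ U^t-\chi|<1/(3L)$ for $0\le t\le t_0+\ell_k$. Its \emph{support} is the set of $y$ with $\chi(U^ty)\ne0$ for some $0\le t\le\ell_k+1$. It is \emph{complete} at $y$ if $\chi(U^ty)=1$ for all $0\le t\le\ell_k$.
\end{definition}

Outside the support, both $\Phi$ and $U^{-1}\Phi U$ are the identity. Where the program is complete, $\Phi$ applies the whole word.

\begin{lemma}\label{lem:program}
For a $t_0$-slow program and $1\le t\le t_0$,
$$
\Phi U^t\Phi^{-1}=U^t\prod_\theta E_\theta\Bigl(\sum_{i:\,\theta_i=\theta}s_i\,(\xi_i\circ U^t-\xi_i)\Bigr).
$$
The coefficients are $k$-tame. For $t=1$ the product is a kick of level $k$.
\end{lemma}

\begin{proof}
Fix the registers which the word does not move, so that all the $\xi_i$ and $\xi_i\circ U^t$ become numbers. The values $L\chi\circ U^{t'}$, $0\le t'\le t_0+\ell_k$, lie in an open interval of length $2/3$. It meets at most one of the intervals $(i-\frac23,i-\frac13)$. Hence there is $i_0$ such that $\xi_i=\xi_i\circ U^t=1$ for $i<i_0$, and $\xi_i=\xi_i\circ U^t=0$ for $i>i_0$.

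By \eqref{eq:shear}, $U^{-t}\Phi U^t$ is obtained from $\Phi$ by replacing each $\xi_i$ by $\xi_i\circ U^t$. In $U^{-t}\Phi U^t\Phi^{-1}$ the first $i_0-1$ shears therefore cancel. What remains is $E_{\theta_{i_0}}(s_{i_0}(\xi_{i_0}\circ U^t-\xi_{i_0}))$, which is the stated formula. The last assertion follows from \eqref{eq:stop}.
\end{proof}

\subsection{The maps \texorpdfstring{$W_k$}{Wk}}
For each type $\theta=(j,\ch,\pm)$ consider the following program of level $k$. Its word acts on the register $j$ in the channel $\ch$. It consists of $D_{k+1}/m_k$ copies of the four factors \eqref{eq:four} of $\operatorname{diag}(e^{\pm m_k/2},e^{\mp m_k/2})$. Its progress function is $\chi^{k+1}_{\theta,3}$. The length of the word is $L=8(k+1)4^k$, so the program is $\tau_k$-slow by Lemma~\ref{lem:windows}\ref{O:slow}. Its support lies in $O^{k+1}_\theta(5)$. We define $W_{k+1}$ as the product of the maps of these programs over all types.

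\begin{lemma}\label{lem:W}
The map $W:=W_{k+1}$ has the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item\label{W:form} It is the identity outside the sets $O^{k+1}_\theta(5)$. On the set with $\theta=(j,\ch,\pm)$, it multiplies $y_j$ by an element of $G_\ch$ which depends only on the registers in $(A_k\cup A_{k+1})\setminus\{j\}$.
\item\label{W:contract} If $s$ vanishes outside $O^{k+1}_\theta(2)$, then $WE_\theta(s)W^{-1}=E_\theta(e^{-D_{k+1}}s)$.
\item\label{W:kick} $U^{-1}WUW^{-1}$ is a kick of level $k$, and it also has the form described in \ref{W:form}.
\item\label{W:norm} $|W^{\pm1}|_r\le e^{C_rD_{k+1}}$, and $\Lip(WU^tW^{-1})\le e^{Cm_k}$ for $0\le t\le\tau_k$.
\item\label{W:switch} If $k$ is odd and $F$ depends only on the registers in $A_k$, then $F\circ W$ depends only on the base, and $\mu_{A_k}(F\circ W)=\mu(F)$.
\end{enumerate}
\end{lemma}

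\begin{proof}
Item (i) holds by construction. On $O^{k+1}_\theta(2)$ the program is complete, so $W$ multiplies $y_j$ by $g:=\operatorname{diag}(e^{\pm D_{k+1}/2},e^{\mp D_{k+1}/2})$. Since $g^{-1}e_\pm(s)g=e_\pm(e^{-D_{k+1}}s)$, we get (ii).

Let $\Phi$ be the map of the program of $\theta$. For $0\le t\le\tau_k$ the map $U^{-t}\Phi U^t$ is the identity outside $O^{k+1}_\theta(5)$. These sets are disjoint, so we can apply Lemma~\ref{lem:program} to each program separately. This gives (iii) and the second bound in (iv). The first bound holds because $W$ is a composition of at most $CD_{k+1}/m_k$ shears with $k$-tame coefficients.

For (v), fix the registers in $A_{k+1}$. They determine which set $O^{k+1}_\theta(5)$, if any, contains the point. So $W$ acts on the other three base registers either trivially, or by multiplying one of them by a function of the other two. Both actions preserve the measure.
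\end{proof}

\section{Construction of \texorpdfstring{$T$}{T}}\label{sec:T}

\subsection{Even levels}
Let $k\ge k_0$ be even, and let $J_k$ be the set of the five registers outside $A_k$. For each $j\in J_k$, each channel $\ch=(a,\iota)$ and each level-$k$ tower $Q$ of $N$, we take a random matrix $g_{j,\ch,Q}\in G_\ch$. It is the product of $m_k$ independent matrices of law $\nu$ and of an independent uniform sign $\pm I$. All these matrices are independent, and their norms are at most $3^{m_k}$.

To $g_{j,\ch,Q}$ we attach a program of level $k$. Its word is the factorisation \eqref{eq:four}, acting on the register $j$. Its progress function is
$$
\chi_Q\bigl(U^{10\iota k\ell_k}y_{l_{a+1}}\bigr)\prod_{\theta\text{ forbidden}}\bigl(1-\chi^{k+1}_{\theta,6}(y)\bigr),
$$
where $\theta=(j',\ch',\pm)$ is \emph{forbidden} if $(j',\ch')=(j,\ch)$ or $j'\in A_k\setminus\{l_a\}$. This function depends only on the registers in $A_k$, and the program is $1$-slow. Its support avoids $O^{k+1}_\theta(5)$ for every forbidden $\theta$. On the support we have
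$$
y_{l_{a+1}}\in Q^\iota:=U^{-10\iota k\ell_k}Q .
$$
Two of these programs either have disjoint supports or act through commuting groups. We let $P_k$ be the product of their maps. It multiplies each register in $J_k$ by an element of $\bG$ which depends only on the registers in $A_k$.

\begin{lemma}\label{lem:random}
Outside a deterministic set of measure at most $6e^{-m_k}$, which depends only on the registers in $A_k$, each $j\in J_k$ is moved by at least one complete program. Consequently, for measurable $F$ with $|F|\le1$,
\begin{equation}\label{eq:average}
\norm{\E(F\circ P_k)-\mu_{J_k}(F)}_{L^2}\le Ce^{-cm_k}.
\end{equation}
\end{lemma}

\begin{proof}
Discard the $y$ for which one of the six points $U^{10\iota k\ell_k}y_l$, $l\in A_k$, is defective. The segment $\{U^ty\ ;\ 0\le t\le\ell_k\}$ meets at most one set $O^{k+1}_\theta(7)$. If this $\theta$ acts on $l_b\in A_k$, take $a=b$. Otherwise take $a$ different from the first index of the channel of $\theta$, and take any $a$ if there is no such $\theta$. Then $\theta$ is not forbidden for the channels $(a,0)$ and $(a,1)$. At least one of the two points $U^{10\iota k\ell_k}y_{l_{a+1}}$ is on a floor in the core of its tower, and the corresponding program is complete.

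Now fix the registers in $A_k$, outside the discarded set. The matrices acting on different registers, or in different channels, are independent. Hence $F\mapsto\E(F\circ P_k)$ acts on $L^2(N^{J_k})$ as a tensor product of five averaging operators. By Lemma~\ref{lem:gap}, each has norm at most $(\sqrt3/2)^{m_k}$ on $L^2_0(N)$. This proves \eqref{eq:average}.
\end{proof}

\subsection{Sign levels}\label{sec:sign}
Let $B\ge p$ be an integer, and let $\calS$ be a set of odd integers larger than $k_0+20B$. Its elements are the \emph{sign levels}. For odd $k\notin\calS$ we put $P_k:=\id$. The data $B$ and $\calS$, and the sets $\calI_k$ and constraints $b_Q$ below, are chosen in Section~\ref{sec:clt}. Until then they are arbitrary, and our constants do not depend on them.

Let $k\in\calS$ and $n_k:=\lfloor h_k/B\rfloor$. In each level-$k$ tower $Q$ of $X$ consider the \emph{blocks} of floors
$$
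I_i:=[(i-1)n_k,in_k),\qquad1\le i\le B,
$$
and let $\calI_k$ be a deterministic set of $p$ indices. Let $\mathscr V_k$ be the partition of $N$ obtained by lifting cells of $N/Z$ of diameter at most $e^{-m_k}$. For each $Q$ we take random functions $b_{Q,i}:\mathscr V_k\to\{0,1\}$, $i\in\calI_k$, subject to
\begin{equation}\label{eq:constraint}
\sum_{i\in\calI_k}b_{Q,i}\equiv b_Q\pmod2 .
\end{equation}
More precisely, $p-1$ of them are chosen uniformly and independently of all other choices, and \eqref{eq:constraint} determines the last.

The $g_{j,\ch,Q}$ and the $b_{Q,i}$ are the \emph{variables} of the construction. Those $g_{j,\ch,Q}$ with $j\le6$ are the \emph{base variables}, and they generate a $\sigma$-algebra $\calB$. In Section~\ref{sec:moments} we add an independent random function $\varphi$. Let $\calF_k$ be generated by $\varphi$ and the variables of levels less than $k$. The \emph{constraints} $b_Q:\mathscr V_k\to\{0,1\}$ of level $k$ may be any $\calF_k$-measurable functions.

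Fix a channel and write $z$ for its element $-I$. For $u\in N$ let $V(u)\in\mathscr V_k$ be the element containing $u$. We would like to use the discontinuous map
$$
\overline P_k(x,u,v):=\bigl(x,uz^{b_{Q,i}(V(u))},v\bigr)\quad\text{if $x\in Q$ has its floor in $I_i$, $i\in\calI_k$},
$$
extended by the identity elsewhere. A shear of $u$ is not allowed to depend on $u$, so we pass through the register $v$.

Let $\sigma$ be a smoothed indicator, at scale $e^{-3m_k}$, of a fixed fundamental domain for $z$ with piecewise smooth boundary. Let $\widetilde b_{Q,i}:=\sum_Vb_{Q,i}(V)\widetilde\1_V$, where the indicators are smoothed on $N/Z$ at the same scale. Write $z=e_+(s_1)e_-(s_2)e_+(s_3)e_-(s_4)$ and put
$$
z(t):=e_+(ts_1)e_-(ts_2)e_+(ts_3)e_-(ts_4).
$$
Consider the word of sixteen shears which performs, in this order,
\begin{equation}\label{eq:commutator}
u\mapsto uz(\sigma(v)),\quad v\mapsto vz(\widetilde b_{Q,i}(u)),\quad u\mapsto uz(\sigma(v)),\quad v\mapsto vz(\widetilde b_{Q,i}(u)).
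\end{equation}
Call $(u,v)$ \emph{regular} if $\widetilde\1_{V(u)}(u)=1$ and $\{\sigma(v),\sigma(vz)\}=\{0,1\}$. The other pairs have measure at most $e^{-m_k}$. Let $(u,v)$ be regular and $b=b_{Q,i}(V(u))$. Since $\widetilde b_{Q,i}$ is $Z$-invariant and $\sigma(v)+\sigma(vz^b)\equiv b\pmod2$, the word \eqref{eq:commutator} sends $(u,v)$ to $(uz^b,v)$.

To $b_{Q,i}$ we attach the $1$-slow program with this word and with progress function
$$
\chi_{Q,I_i}(x)\prod_\theta\bigl(1-\chi^{k+1}_{\theta,6}(x)\bigr).
$$
These programs have disjoint supports, which avoid all the sets $O^{k+1}_\theta(5)$. We let $P_k$ be the product of their maps. It fixes the base. We have $P_k(y)=\overline P_k(y)$ unless one of the following occurs:
\begin{equation}\label{eq:exceptions}
\begin{gathered}
y\in\textstyle\bigcup_\theta O^{k+1}_\theta(8),\qquad x\text{ is defective},\qquad(u,v)\text{ is not regular},\\
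\text{the floor of $x$ lies in $I_i\setminus I_i^\circ$ for some $i\in\calI_k$}.
\end{gathered}
\end{equation}
The last set has measure at most $C/k$. Hence $\mu(P_k\ne\overline P_k)\le\varepsilon_k$, for a sequence $\varepsilon_k\to0$ which does not depend on any choice.

\subsection{Convergence}

\begin{lemma}\label{lem:kick}
For every $k\ge k_0$ we have $|P_k^{\pm1}|_r\le e^{C_rm_k}$, and
$$
P_kW_{k+1}U(P_kW_{k+1})^{-1}=U\calK_k
$$
for a kick $\calK_k$ of level $k$.
\end{lemma}

\begin{proof}
Adding the coefficients of programs with disjoint supports, we can write $P_k$ as a composition of boundedly many shears with $k$-tame coefficients. This gives the bound. If $\Phi$ and $\Phi'$ are the maps of distinct programs of $P_k$, then $\Phi$ and $U^{-1}\Phi U$ commute with $\Phi'$ and $U^{-1}\Phi'U$. So $U^{-1}P_kUP_k^{-1}$ is a kick, by Lemma~\ref{lem:program}. It remains to check that $P_k$ commutes with the kick $\calK$ of Lemma~\ref{lem:W}\ref{W:kick}.

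For odd $k$ the two maps have disjoint supports. Let $k$ be even and $\theta=(j',\ch',\pm)$. The set $O^{k+1}_\theta(5)$ is invariant under both maps. On it, $\calK$ multiplies $y_{j'}$ by an element of $G_{\ch'}$ which depends only on the registers in $A_k$, and $P_k$ fixes these registers. There are two cases.

If $j'\notin A_k$, the programs acting on the register $j'$ in the channel $\ch'$ are trivial on this set, and the others commute with $\calK$.

If $j'=l_a$, only the channels $(a,0)$ and $(a,1)$ are active on this set. Their cutoffs $1-\chi^{k+1}_{\theta',6}$ equal $1$ at its points and at their next $\ell_k$ iterates. Their timers and the register $l_{a+1}$ are different from $l_a$. So the matrices applied by $P_k$ do not depend on $y_{l_a}$ there, and again the two maps commute.
\end{proof}

Define
$$
H_{k_0}:=W_{k_0},\qquad H_{k+1}:=H_kP_kW_{k+1},\qquad T_k:=H_kUH_k^{-1}.
$$
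The map $H_k$ is $\calF_k$-measurable and preserves $\mu$. It covers a $\calB$-measurable map of $X$, preserves the measure on the fibres, and commutes with the action of $Z$ on $u$.

\begin{proposition}\label{prop:conv}
For all values of the variables, $T_k$ converges in the $\calC^\infty$ topology to a $\mu$-preserving diffeomorphism $T=T_\infty$ of zero topological entropy. Let $k_0\le k<K\le\infty$ and $0\le t\le\tau_k$. Then the maps $H_k^{\pm1}$, $(H_kP_k)^{\pm1}$ and $T_{k+1}^t$ are $e^{CD_k}$-Lipschitz, and
\begin{equation}\label{eq:shadow}
\sup_yd(T_K^ty,T_{k+1}^ty)\le e^{-D_{k+1}/3}.
\end{equation}
\end{proposition}

\begin{proof}
Lemmas~\ref{lem:W}\ref{W:norm} and~\ref{lem:kick} bound $|H_k^{\pm1}|_r$ and $|(H_kP_k)^{\pm1}|_r$ by $e^{C_rD_k}$. The map $T_{k+1}^t$ is the conjugate of $W_{k+1}U^tW_{k+1}^{-1}$ by $H_kP_k$. This gives all the Lipschitz bounds.

By Lemma~\ref{lem:kick}, $T_{k+1}=T_k\Theta_k$ with $\Theta_k:=H_k\calK_kH_k^{-1}$. By Lemma~\ref{lem:W}\ref{W:contract}, $W_k\calK_kW_k^{-1}$ is the time-one map of a vector field of $\calC^r$ norm at most $e^{C_rm_k-D_k}$. For $k>k_0$ we conjugate further by $H_{k-1}P_{k-1}$, which costs a factor $e^{C_rD_{k-1}}\le e^{C_rm_k}$. So $\Theta_k$ is the time-one map of a vector field of $\calC^r$ norm at most
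$$
e^{(C_r-k)m_k}.
$$
These numbers are summable for each $r$. Therefore the products $\Theta_{k_0}\cdots\Theta_k$ and their inverses converge in $\calC^\infty$.

Since $k_0$ is large, $T_K=T_{k+1}\Theta$ for a map $\Theta$ which moves points by at most $e^{-D_{k+1}/2}$. Replacing $T_K$ by $T_{k+1}$ one factor at a time, we get
$$
d(T_K^ty,T_{k+1}^ty)\le e^{-D_{k+1}/2}\sum_{i=1}^t\Lip(T_{k+1}^i)\le\tau_ke^{CD_k-D_{k+1}/2},
$$
and \eqref{eq:shadow} follows.

For fixed $\varepsilon>0$ and large $k$, an $\varepsilon e^{-CD_k}$-net is thus $(\tau_k,2\varepsilon)$-spanning for $T$. We have $D_k/\tau_k\to0$, and topological entropy can be computed with a lower limit over spanning sets \cite[\S7.2]{Walters}. So the entropy is zero.
\end{proof}

\section{Mixing of order \texorpdfstring{$R$}{R}}\label{sec:mixing}

We write $\P,\E$ for the probability and expectation over the random choices. We write $\bP,\bE$ when a point $y$ of law $\mu$ is also sampled independently. Fix a finite level $K$. For $y\in M$ and $k\le K$ put
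$$
y^{(k)}:=H_k^{-1}H_Ky,\quad\text{so that}\quad y^{(k)}=P_kW_{k+1}y^{(k+1)}\quad\text{for }k<K.
$$
For all values of the variables, $y^{(k)}$ has law $\mu$.

We say that $y$ \emph{reads} a variable of level $k<K$ if $W_{k+1}y^{(k+1)}$ lies in the support of its program. Whether it does so depends only on $x$ and on the base variables of levels larger than $k$. Given $y$ and $\calB$, the point $y^{(k)}$ is a function of the variables of levels at least $k$ which $y$ reads. A point reads at most one variable at each sign level.

A finite family of points \emph{exposes} a tower $Q$ of a sign level if its members together read all $p$ variables $b_{Q,i}$. The \emph{$k$-free model} is obtained by dropping \eqref{eq:constraint} at all levels at least $k$. In it, the variables of these levels are independent of each other and of $\calF_k$.

\begin{lemma}\label{lem:free}
Fix a finite family of points $y$ and condition on $\calF_k\vee\calB$. If the family exposes no tower of level at least $k$, then the joint law of the points $y^{(k)}$ is the same as in the $k$-free model.
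\end{lemma}

\begin{proof}
The conditioning determines which variables are read. Reveal them level by level, upwards. Given $\calF_{k'}\vee\calB$, any $p-1$ of the variables $b_{Q,i}$ of a tower of level $k'$ are independent and uniform, whatever $b_Q$ is. Different towers are conditionally independent. So at each level the variables which are read have their free law, conditionally on all lower levels.
\end{proof}

\begin{lemma}\label{lem:collision}
Let $k$ be even, $k_0\le k<K$ and $\tau_k\le t\le\tau_K$. The $\bP$-probability that $y$ and $U^ty$ read a common variable of level $k$ is at most $Ce^{-m_k/2}$.
\end{lemma}

\begin{proof}
The support of a program in a channel $(a,\iota)$ avoids the windows in which $W_{k+1}$ moves the register $l_{a+1}$. So it is enough to bound the probability $\pi_k$ of the event
\begin{equation}\label{eq:collision}
y^{(k+1)}_l\in Q^\iota\quad\text{and}\quad(U^ty)^{(k+1)}_l\in Q^\iota\quad\text{for some $l\in A_k$, some $\iota$ and some $Q$}.
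\end{equation}

\step1{If $t\le\tau_{k+2}$, then $\pi_k\le Ce^{-m_k/2}$.}
Put $y':=y^{(k+1)}$. Then $(U^ty)^{(k+1)}=H_{k+1}^{-1}T_K^tH_{k+1}y'$. By Proposition~\ref{prop:conv}, this point is within $e^{-m_k}$ of
$$
y'':=H_{k+1}^{-1}T_{K'}^tH_{k+1}y',\quad\text{where }K':=\min\{K,k+3\}.
$$
Thus \eqref{eq:collision} implies $d(y''_l\kappa^{-i},y'_l)\le2e^{-m_k}$ for some $|i|<4h_k<t$. We claim that $y''_l=y'_l\kappa^tg$, with $g\in\bG$ independent of $y'_l$ for fixed values of the variables.

If $K'=k+1$, then $g=I$. Otherwise, on the base we have $y'=W_{k+2}\hat y$ and $y''=W_{k+2}\Psi\hat y$. Here $\hat y$ has law $\mu$, and $\Psi$ is either $U^t$ or its conjugate by $P_{k+2}W_{k+3}$. Since $k+2$ is even, $\Psi$ acts autonomously on the registers in $A_{k+2}$. It multiplies each register in $A_k$ by $\kappa^t$ and by an element of $\bG$ depending only on the registers in $A_{k+2}$. In particular, the base registers of $\Psi\hat y$ other than $l$ do not depend on $\hat y_l$. By Lemma~\ref{lem:W}\ref{W:form},
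$$
y'_l=\hat y_lg_1\quad\text{and}\quad y''_l=\hat y_l\kappa^tg_2,
$$
where $g_1,g_2\in\bG$ are functions of the other registers of $\hat y$. Given those registers, $y'_l$ has law $\mu$. This proves the claim.

Lemma~\ref{lem:return} now gives $\pi_k\le Ch_k\tau_{k+2}e^{-m_k}\le Ce^{-m_k/2}$.

\step2{If $t>\tau_{k+2}$, then $\pi_k\le\pi_{k+2}+Ce^{-m_k/2}$.}
Here $K>k+2$. Fix $l$ and $\iota$, and put $F_Q:=\1_{\{y_l\in Q^\iota\}}\circ W_{k+2}$ and $\overline F_Q:=\E(F_Q\circ P_{k+2})$. By \eqref{eq:average} and Lemma~\ref{lem:W}\ref{W:switch},
$$
\norm{\overline F_Q-\mu(Q)}_{L^2}\le Ce^{-cm_{k+2}}.
$$
Only base variables are involved in \eqref{eq:collision}. Condition on $y$ and on those of levels larger than $k+2$. If the two points read no common variable of level $k+2$, the probability that both fall in $Q^\iota$ is a product of two values of $\overline F_Q$. By the Cauchy--Schwarz inequality, this case contributes at most
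$$
\sum_Q\norm{\overline F_Q}_{L^2}^2\le2\max_Q\mu(Q)+Ce^{Cm_k-2cm_{k+2}}\le Ce^{-m_k/2}.
$$
The remaining case has probability at most $\pi_{k+2}$.

\medskip
We apply Step~2 repeatedly until Step~1 applies, and add the errors.
\end{proof}

\begin{proposition}\label{prop:annealed}
Let $k\ge k_0$ be even, $K\ge k+3$ and $s\le R$. Let $t_1,\dots,t_s$ have pairwise distances in $[\tau_{k+2},\tau_K]$, and let $F_1,\dots,F_s:M\to[-1,1]$ be $\calF_k$-measurable random Borel functions. Then
$$
\E\Bigl|\int\prod_{i=1}^sF_i\bigl((U^{t_i}y)^{(k)}\bigr)\,d\mu(y)-\prod_{i=1}^s\mu(F_i)\Bigr|^2\le Ce^{-cm_k}.
$$
\end{proposition}

\begin{proof}
Condition on $\calF_k$ and call the integral $\mathcal J$. It is enough to show that $\E\mathcal J^e=\prod_i\mu(F_i)^e+O(e^{-cm_k})$ for $e=1,2$. We treat $e=2$. The case $e=1$ is the same with one sample instead of two.

Write $\mathcal J^2$ as an integral over two independent points $y,y'$. The integrand has $2s$ factors, attached to the points $U^{t_i}y$ and $U^{t_i}y'$. By Lemma~\ref{lem:towers}, a point of the first sample and a point of the second read a common variable of an even level $k'$, or variables of a common tower of a sign level $k'$, with probability at most $Ce^{-m_{k'}/2}$. Since $s<p$, a tower can only be exposed in this way. So Lemma~\ref{lem:free} lets us pass to the $k$-free model, at a cost $Ce^{-m_k/2}$. By the same bound and Lemma~\ref{lem:collision}, outside an event of probability $Ce^{-m_k/2}$ no two of the $2s$ points read a common variable of level $k$ or $k+2$.

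First integrate over the variables of level $k$, with all the higher ones fixed. When no variable is read twice, the expectation factorises, and each $F_i\circ P_k$ is replaced by $\E(F_i\circ P_k)$. Each of these functions is evaluated at a point of law $\mu$. By \eqref{eq:average} we may replace it by $\mu_{J_k}(F_i)$, with total error $Ce^{-cm_k}$.

The function $\mu_{J_k}(F_i)\circ W_{k+1}$ depends only on the registers in $A_k$, and $P_{k+1}$ fixes the base. So the factors are now the functions
$$
F_i':=\mu_{J_k}(F_i)\circ W_{k+1}\circ W_{k+2},
$$
evaluated at $(U^{t_i}y)^{(k+2)}$ and $(U^{t_i}y')^{(k+2)}$. By Lemma~\ref{lem:W}\ref{W:switch}, $\mu_{J_{k+2}}(F_i')=\mu(F_i)$. Integrating in the same way over the variables of level $k+2$ therefore replaces each factor by the constant $\mu(F_i)$, with error $Ce^{-cm_k}$.
\end{proof}

\begin{theorem}\label{thm:mixing}
Almost surely, $(T,\mu)$ is mixing of order $R$ at rate $e^{-\lambda(n)}$.
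\end{theorem}

\begin{proof}
Let $0=t_1<\dots<t_s$ with $2\le s\le R$, and let $\Delta$ be the smallest gap. It is enough to treat large $\Delta$.

\step1{Almost surely, \eqref{eq:mixing} holds for the tuples whose gaps are all at most $\Delta^{3^s}$.}
For even $k$, partition $M$ into cells of diameter $e^{-c'm_k}$, where $c'>0$ is small. Let $\Sigma_k$ be the sum of the left sides of \eqref{eq:mixing} over all $s\le R$, all tuples of indicators of cells, and all times $0=t_1<\dots<t_s\le e^{c'm_k}$ with gaps at least $\tau_{k+2}$.

Apply Proposition~\ref{prop:annealed} to the indicators composed with $H_k$, and let $K\to\infty$. The limit is justified because the $T_K$ preserve $\mu$ and converge uniformly. If $c'$ is small enough, we get
$$
\E\Sigma_k\le Ce^{(\dim M+1)Rc'm_k-cm_k/2}\le Ce^{-2c'm_k}.
$$
By the Borel--Cantelli lemma, almost surely $\Sigma_k\le e^{-c'm_k}$ for all large $k$.

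Now choose the even $k$ with $\tau_{k+2}\le\Delta<\tau_{k+4}$. By \eqref{eq:scales} we have $t_s\le e^{c'm_k}$. Replacing $\gamma$-H\"older functions by functions constant on cells, we bound the left side of \eqref{eq:mixing} by $Ce^{-\gamma c'm_k}\prod_i\norm{f_i}_{\calC^\gamma}$. Since $2^{k^2}\le\Delta$, \eqref{eq:scales} also gives
$$
m_k\ge\Delta\exp\bigl(-C\sqrt{\log\Delta}\,\log\log\Delta\bigr).
$$
Hence $\gamma c'm_k\ge\lambda(\Delta)$ for large $\Delta$.

\step2{The other tuples are handled by induction on $s$.}
For $s=2$ there are none. Suppose that some gap exceeds $\Delta^{3^s}$. The $s-1$ gaps miss one of the $s$ intervals $(\Delta^{3^i},\Delta^{3^{i+1}}]$, $0\le i<s$. Call it $(\Delta_1,\Delta_1^3]$. Cutting at the gaps larger than $\Delta_1^3$ gives at least $2$ and at most $s-1$ clusters.

View the product of the observables in a cluster as one observable at the first time of that cluster. Its H\"older norm is at most $e^{C\Delta_1}$ times the product of their norms. By the induction hypothesis the integral factorises over the clusters, with error at most a constant times
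$$
e^{C\Delta_1-\lambda(\Delta_1^3)}\prod_i\norm{f_i}_{\calC^\gamma}\le e^{-\Delta}\prod_i\norm{f_i}_{\calC^\gamma}.
$$
A second application of the induction hypothesis, inside each cluster, completes the proof.
\end{proof}

\section{Moments of Birkhoff sums}\label{sec:moments}

Fix a nonzero $f_0\in\calC^\infty(N,[-1,1])$ with $f_0(uz_\ch)=-f_0(u)$ for every channel. It exists because $Z$ acts freely. Partition $X$ into cells $V$ of diameter at most $\delta$, where $\delta$ is fixed in Lemma~\ref{lem:second}. Let
$$
\varphi:=\sum_V\pm\widetilde\1_V\quad\text{and}\quad f(x,u,v):=\varphi(x)f_0(u).
$$
The signs are uniform and independent. The indicators are smoothed so finely that the deterministic set $\{\varphi^2\ne1\}$ has measure at most $1/100$. Then $|f|\le1$ and $\mu(f)=0$. The only purpose of $\varphi$ is to keep the variance positive.

From now on we assume that the sign levels are sparse, in the sense that
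\begin{equation}\label{eq:sparse}
\ell_k\ge\tau_{k'+3}^{2p}\ \text{ for all }k'<k\text{ in }\calS,\qquad\text{and}\qquad\varepsilon_*:=\sum_{k\in\calS}\varepsilon_k<\infty .
\end{equation}
In this section $k\in\calS$, $K\in\{k,k+1\}$ and $f_t:=f(H_KU^ty)$. \emph{Weights} are random variables $\omega_t\in[0,1]$ which depend only on $x$ and on the base variables. Sums over $t$ run over a deterministic interval of $n$ integers, with $\ell_k\le n\le\tau_k$.

For $\Delta\ge\tau_{k_0}$ let $k(\Delta)$ be the largest even integer with $\tau_{k(\Delta)}\le\Delta$, and put $\rho(\Delta):=e^{-m_{k(\Delta)}/2}$. For smaller $\Delta$ put $\rho(\Delta):=1$. By \eqref{eq:scales}, $\rho(\Delta)\le Ce^{-\sqrt\Delta}$.

\begin{lemma}\label{lem:odd}
Consider $s\le2p$ points $y^1,\dots,y^s$ with base coordinates $U^{t_i}x$. Suppose that $\tau_{k_0}\le\Delta\le|t_1-t_i|\le\tau_k$ for all $i>1$. There is an event depending on $x$ and $\calB$, of probability at most $C\rho(\Delta)$, outside which
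$$
\E\Bigl[\prod_if(H_Ky^i)\Bigm|\calB\Bigr]=0
$$
unless the points expose a tower of level larger than $k(\Delta)$.
\end{lemma}

\begin{proof}
Put $k':=k(\Delta)$, so that $k'<K$. By Lemmas~\ref{lem:random} and~\ref{lem:collision}, outside an event of probability $C\rho(\Delta)$ there is a variable $g=g_{7,\ch,Q}$ of level $k'$ whose program is complete for the first point and which no other point reads. Condition on $\calF_{k'}\vee\calB$ and use Lemma~\ref{lem:free}. In the $k'$-free model, the substitution $g\mapsto-g$ preserves the law. It multiplies the coordinate $u$ of $(y^1)^{(k')}$ by $z_\ch$ and does not affect the other points. Since $H_{k'}$ commutes with $Z$, the product changes sign.
\end{proof}

Two points never expose a tower. With the constant $C\ge1$ of Lemma~\ref{lem:odd}, put
$$
\psi(\varepsilon):=\sum_{t\in\Z}\min\{\varepsilon,C\rho(|t|)\},
$$
and note that $\psi(\varepsilon)\to0$ as $\varepsilon\to0$.

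\begin{lemma}\label{lem:second}
The following hold for all weights.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item\label{S:small} $\bE(\sum_t\omega_tf_t)^2\le n\,\psi(\max_t\bE\omega_t)$.
\item\label{S:v} Let $f'_t$ be obtained from $f_t$ by replacing $v$ by an independent copy. Then $\bE(\sum_t\omega_t(f_t-f'_t))^2\le4n\,\psi(2\varepsilon_*)$.
\item\label{S:off} One can fix $\delta$, independently of all the choices in Section~\ref{sec:sign}, so that for $K=k$ large enough
$$
\sum_{t\ne t'}|\bE(\omega_t\omega_{t'}f_tf_{t'})|\le n\,\mu(f_0^2)/100 .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
The term $|\bE(\omega_t\omega_{t'}f_tf_{t'})|$ is at most $\bE\omega_t$. By Lemma~\ref{lem:odd} it is also at most $C\rho(|t-t'|)$. This gives (i).

Two points which differ only in $v$ keep this property under all the maps $W_{k'}$, under $P_{k'}$ for $k'\notin\calS$, and under $\overline P_{k'}$ for $k'\in\calS$. Hence $\bP(f_t\ne f'_t)\le2\varepsilon_*$. Now (ii) follows in the same way as (i).

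For (iii), apply Lemma~\ref{lem:free} at level $k_0$. It shows that, given $y$ and $\calB$, the pair $(H_kU^ty,H_kU^{t'}y)$ is independent of $\varphi$. So the conditional expectation of $f_tf_{t'}$ vanishes unless the base coordinates of these two points are within distance $\delta$. Let $T_X$ be the map induced by $T$ on $X$. It depends only on the base variables. By Theorem~\ref{thm:mixing} with $\calS=\emptyset$ it is almost surely mixing, so its periodic points form a null set. By \eqref{eq:shadow}, once $e^{-D_k/3}\le\delta$ and $|t-t'|\le\tau_{k-1}$, the term with indices $t,t'$ is at most
$$
\bP\bigl(d(x,T_X^{|t-t'|}x)\le2\delta\bigr).
$$
For fixed $t-t'\ne0$ this tends to $0$ with $\delta$. We first choose $t_0$ so that $\sum_{t>t_0}C\rho(t)$ is small, and then choose $\delta$ to make the terms with $0<|t-t'|\le t_0$ small.
\end{proof}

\begin{proposition}\label{prop:moments}
For all weights, $\bE(\sum_t\omega_tf_t)^{2p}\le Cn^p$.
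\end{proposition}

\begin{proof}
If $K=k+1$, split the weights into $p+1$ families, according to the index $i$ of the level-$k$ variable read by $U^ty$, if there is one. By Minkowski's inequality we may treat the families separately. So we may assume that no tower of level $k$ is exposed by points of nonzero weight.

Expand the power. For a tuple $(t_1,\dots,t_{2p})$ put $\Delta:=\max_i\min_{j\ne i}|t_i-t_j|$. Joining times at distance at most $\Delta$ gives at most $p$ clusters, so at most $Cn^p(\Delta+1)^{2p}$ tuples have a given $\Delta$. Hence the tuples whose terms are bounded by $C\rho(\Delta)$ contribute at most $Cn^p$ in total. If $k$ is the first sign level, Lemma~\ref{lem:odd} shows that these are all the tuples.

Otherwise let $k^-$ be the preceding sign level, and put $\tau^*:=\tau_{k^-+3}$. If $\Delta\ge\tau^*$, then $k(\Delta)>k^-$, and Lemma~\ref{lem:odd} again gives the bound $C\rho(\Delta)$.

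Next suppose that no $p$ of the times lie in an interval of length $\tau^*$. If a tower of a sign level $k'\le k^-$ is exposed, then two times at distance at least $\tau^*$ read variables of that tower. Apply Proposition~\ref{prop:annealed} at the even level $k'+1$, with $F_1=F_2=\1_Q\circ W_{k'+1}$. It bounds the probability of this event by
$$
C\sum_Q\bigl(\mu(Q)^2+e^{-cm_{k'+1}/2}\bigr)\le Ce^{-m_{k'}/2}.
$$
The sum over $k'>k(\Delta)$ is at most $C\rho(\Delta)$. So these tuples also have terms bounded by $C\rho(\Delta)$.

In the remaining tuples $\Delta<\tau^*$, and $p$ of the times lie in an interval of length $\tau^*$. At scale $\tau^*$ they have at most $1+p/2\le p-1$ clusters. By \eqref{eq:sparse} their number is at most $Cn^{p-1}(\tau^*)^{2p}\le Cn^p$.
\end{proof}

\section{Failure of the central limit theorem}\label{sec:clt}

We now choose the data of Section~\ref{sec:sign}. The symbol $o(1)$ denotes a quantity which tends to $0$ as $k\to\infty$, uniformly in the choices made at lower sign levels.

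\subsection{Block sums}
Let $k\in\calS$, and write $n=n_k$ and $h=h_k$. Put
$$
\omega^*:=\prod_\theta(1-\chi^k_{\theta,6})\quad\text{and}\quad F:=\omega^*\cdot f\circ H_k .
$$
We have $\mu(\omega^*\ne1)=o(1)$. The map $W_k$ is the identity where $\omega^*\ne0$, so $F=\omega^*\cdot f\circ H_{k-1}P_{k-1}$. Hence
\begin{equation}\label{eq:LipF}
\Lip(F)\le Ce^{CD_{k-1}}=e^{o(m_k)}.
\end{equation}
Let $\underline M:=\bigcup_Q\underline Q\times N^2$, where $Q$ runs over the level-$k$ towers of $X$. Then $1/(4h)\le\mu(\underline M)\le1/h$. We write $\underline\bP,\underline\bE$ when $y$ is conditioned to lie in $\underline M$. For $y\in\underline M$ define the $\calF_k$-measurable block sums
$$
Y_i(y):=n^{-1/2}\sum_{t\in I_i^\circ}F(U^ty),\qquad1\le i\le B .
$$
Given $\calI_k$, let $\Pi:=\prod_{i\in\calI_k}Y_i$. Let $\overline\Pi$ be the function whose value on each set $\underline Q\times V\times N$, $V\in\mathscr V_k$, is the average $\overline\Pi(Q,V)$ of $\Pi$ over that set.

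\begin{lemma}\label{lem:blocks}
There are constants $B$, $c_2>0$ and $\varepsilon_0>0$ with the following property. If $\varepsilon_*\le\varepsilon_0$ and $k\in\calS$ is large, then $\calI_k$ can be chosen so that $\underline\bE|\overline\Pi|\ge c_2$.
\end{lemma}

\begin{proof}
\leavevmode
\step1{With constants independent of $B$, and for $k$ large in terms of $B$,
\begin{equation}\label{eq:Y}
\frac1B\sum_i\underline\bE Y_i^2\ge c,\qquad\frac1B\sum_i\underline\bE Y_i^{2p}\le C,\qquad\frac1B\sum_i\underline\bE(Y_i-Y_i')^2\le C\psi(2\varepsilon_*),
\end{equation}
where $Y_i'$ is computed with an independent copy of $v$.}
Let $y$ have law $\mu$. Along the orbit of $x$, at most one block starts at a time in $[0,n)$. For $0\le t<2n$, put $\omega_t:=\omega^*(U^ty)$ if such a block exists and $t$ falls in its core. Put $\omega_t:=0$ otherwise. The event that a block of a given index starts at a given time has probability $\mu(\underline M)$. So, with $K=k$,
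$$
\bE\Bigl(n^{-1/2}\sum_t\omega_tf_t\Bigr)^e=n\mu(\underline M)\sum_i\underline\bE Y_i^e\qquad\text{for }e\ge1,
$$
and the same holds for the differences $f_t-f_t'$ and $Y_i-Y_i'$. Moreover $1/5\le Bn\mu(\underline M)\le1$. The two upper bounds now follow from Proposition~\ref{prop:moments} and Lemma~\ref{lem:second}\ref{S:v}.

For the lower bound, the integral of $f_t^2$ over $(u,v)$ is $\mu(f_0^2)$ times a value of $\varphi^2$. A core has $(1-o(1))n$ floors. Therefore
$$
\sum_t\bE(\omega_t^2f_t^2)\ge\mu(f_0^2)\,n\Bigl(\frac15-\frac2{100}-o(1)\Bigr).
$$
By Lemma~\ref{lem:second}\ref{S:off}, the off-diagonal terms add up to at most $2n\mu(f_0^2)/100$.

\step2{Some set $\calI_k$ gives $\underline\bE|\Pi|\ge3c_2$.}
By \eqref{eq:Y} and the Paley--Zygmund inequality, there is $c_1>0$, independent of $B$, such that the number of indices $i$ with $|Y_i|\ge c_1$ has mean at least $c_1B$. Fix $B:=\lceil2p/c_1\rceil$. This number is then at least $p$ with probability at least $c_1/2$. So for some set $\calI_k$ of $p$ indices,
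$$
\underline\bE|\Pi|\ge\frac{c_1^{p+1}}{2B^p}=:3c_2 .
$$

\step3{We have $\underline\bE|\Pi-\overline\Pi|\le2c_2$.}
Replace the factors $Y_i$ by $Y_i'$ one at a time, and use H\"older's inequality and \eqref{eq:Y}. This gives
$$
\underline\bE\Bigl|\Pi-\int\Pi\,d\mu(v)\Bigr|\le C_B\,\psi(2\varepsilon_*)^{1/2},
$$
which is at most $c_2$ if $\varepsilon_0$ is small. Since $p$ is even, $\Pi$ is invariant under the action of $Z$ on $u$. By \eqref{eq:LipF}, the oscillation of $\int\Pi\,d\mu(v)$ on a set $\underline Q\times V$ is therefore at most $Cn^{p/2}e^{o(m_k)-m_k}=o(1)$.
\end{proof}

\subsection{The constraints}
For $\varsigma\in\{-1,1\}$ define the constraints of level $k$ by
$$
(-1)^{b_Q(V)}=\varsigma\,\sgn\overline\Pi(Q,V),
$$
with $\sgn0:=1$. They are $\calF_k$-measurable. We write $\bE_\varsigma$ for the resulting expectation.

\begin{proposition}\label{prop:shift}
There is an integer $\Lambda$ such that, if $\varepsilon_*\le\varepsilon_0$ and $k\in\calS$ is large, then
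$$
\Sigma:=n^{-1/2}\sum_{t=0}^{\Lambda h-1}f(H_{k+1}U^ty)
$$
satisfies $\bE_+\Sigma^p-\bE_-\Sigma^p\ge1$.
\end{proposition}

\begin{proof}
We take $k\ge\Lambda$, so that $\Lambda h\le\tau_k$. Put $\omega_t:=0$ if the floor of $U^tx$ lies in $I_i\setminus I_i^\circ$ for some $i\in\calI_k$, and $\omega_t:=\omega^*(U^ty)$ otherwise. Let
$$
\Xi:=n^{-1/2}\sum_{t=0}^{\Lambda h-1}\omega_tf(H_k\overline P_kU^ty)=\Xi_0+\sum_Q\sum_{i\in\calI_k}(-1)^{b_{Q,i}(V(u))}\,Y_{Q,i}.
$$
Here $Y_{Q,i}$ is the sum of $n^{-1/2}F(U^ty)$ over the times $0\le t<\Lambda h$ spent in the core of the block $I_i$ of $Q$. The term $\Xi_0$ collects the times outside the blocks with index in $\calI_k$. Both are $\calF_k$-measurable.

The orbit segment meets at most $\Lambda+1$ towers. It passes through each only once, because $d(U^tx,x)\ge c/|t|$ for $t\ne0$. List these towers in the order of the visits. Then $\Xi_0$ and the $Y_{Q,i}$ are weighted sums, and Proposition~\ref{prop:moments} bounds $\Xi$ in $L^{2p}$ by a constant depending on $\Lambda$ and $B$. It gives the same kind of bound for $\Sigma$.

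\step1{If $\Lambda$ is large, then $\bE_+\Xi^p-\bE_-\Xi^p\ge2$.}
Expand $\Xi^p$ and condition on $y$ and $\calF_k$. The expectation of a product of at most $p$ signs does not depend on $\varsigma$, unless the product consists of the $p$ distinct signs of one tower. Hence
$$
\bE_+\Xi^p-\bE_-\Xi^p=2\,p!\ \bE\sum_Q\sgn\overline\Pi(Q,V(u))\prod_{i\in\calI_k}Y_{Q,i}.
$$
If a tower is entered at a time $t$ with $0\le t\le(\Lambda-1)h$, its product equals $\Pi(U^ty)$. By Lemma~\ref{lem:blocks}, these towers contribute to the last expectation at least
$$
(\Lambda-1)h\,\mu(\underline M)\,\underline\bE|\overline\Pi|\ge\frac{(\Lambda-1)c_2}4 .
$$
There are at most two other towers. Their sums $Y_{Q,i}$ involve only the first $h$ times or only the last $h$ times. By H\"older's inequality and Proposition~\ref{prop:moments}, they contribute at most $C(h/n)^{p/2}\le C(2B)^{p/2}$ in absolute value. This bound does not depend on $\Lambda$, and the claim follows.

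\step2{For fixed $\Lambda$ and $\varsigma$, we have $\bE_\varsigma\Sigma^p-\bE_\varsigma\Xi^p=o(1)$.}
With probability $1-o(1)$, the point $y$ is outside all the sets $O^{k+1}_\theta(8)$, the pair $(u,v)$ is regular, and no point $U^tx$ with $0\le t<\Lambda h$ is defective. In that case, by Lemma~\ref{lem:windows}\ref{O:slow}, the orbit avoids the sets $O^{k+1}_\theta(7)$ up to time $2\tau_k$. So $W_{k+1}$ fixes these points, and all the cutoffs $1-\chi^{k+1}_{\theta,6}$ equal $1$ at them. As in \eqref{eq:exceptions}, it follows that $H_{k+1}U^ty=H_k\overline P_kU^ty$ whenever $\omega_t\ne0$. On this event,
$$
\Sigma-\Xi=n^{-1/2}\sum_t(1-\omega_t)f(H_{k+1}U^ty).
$$
Since $\bE(1-\omega_t)=o(1)$, Lemma~\ref{lem:second}\ref{S:small} shows that the right side tends to $0$ in $L^2$. Thus $\Sigma-\Xi\to0$ in probability. Both variables are bounded in $L^{2p}$, so their moments of order $p$ differ by $o(1)$.
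\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
For item \ref{A:nomix} we need a variant of the cumulant argument of \cite{BG}.

\begin{lemma}\label{lem:cumulants}
Suppose that a diffeomorphism is mixing of order $p$ at rate $e^{-n^\beta}$ for some $0<\beta<1$, and that $f$ is smooth with mean zero. Then $\mu((S_nf/\sqrt n)^p)$ converges.
\end{lemma}

\begin{proof}
Let $2\le s\le p$, and let $t_1\le\dots\le t_s$ have largest gap $D\ge2$. Put $D^{(i)}:=D^{(\beta/2)^i}$. The gaps miss one of the intervals $(D^{(i+1)},D^{(i)})$, $0\le i<s$. Cut at the gaps of size at least $D^{(i)}$, which gives at least two clusters.

As in the proof of Theorem~\ref{thm:mixing}, the integral of the product of any subfamily of the $f\circ T^{t_j}$ factorises over the clusters. The error is at most $C\exp(CD^{(i+1)}-(D^{(i+1)})^2)$. The joint cumulant is a polynomial in these integrals, and it vanishes when they factorise exactly. So it is $O(e^{-D^a})$ for some $a>0$.

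It follows that the cumulant of order $s$ of $S_nf$ is $O(n)$, and that $\mu((S_nf)^2)/n$ converges. The cumulants of $S_nf/\sqrt n$ of orders at most $p$ therefore converge, and so does its moment of order $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The constants $k_0$, $\delta$, $B$, $\varepsilon_0$ and $\Lambda$ have been fixed in this order, independently of $\calS$. Choose $\calS=\{k_1<k_2<\cdots\}$ satisfying \eqref{eq:sparse}, with $\varepsilon_*\le\varepsilon_0$ and with $k_1$ so large that Lemma~\ref{lem:blocks} and Proposition~\ref{prop:shift} apply at every sign level. Put $N_j:=\Lambda h_{k_j}$ and
$$
M_j:=\bE\Bigl(N_j^{-1/2}\sum_{t=0}^{N_j-1}f\circ T_{k_j+1}^t\Bigr)^p .
$$
This number depends only on the choices made at the levels $k_1,\dots,k_j$. We make them successively. At level $k_j$ we take $\calI_{k_j}$ from Lemma~\ref{lem:blocks}. By Proposition~\ref{prop:shift}, the two values of $\varsigma$ give values of $M_j$ which differ by at least $c_3:=(2\Lambda B)^{-p/2}$. So for $j\ge2$ we can choose $\varsigma$ with $|M_j-M_{j-1}|\ge c_3/2$. This completes the definition of the random pair $(T,f)$.

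Consider the random numbers
$$
\alpha_j:=\mu\bigl((S_{N_j}f/\sqrt{N_j})^p\bigr)\quad\text{and}\quad\alpha_j^*:=\mu\bigl((S_{N_j}f/\sqrt{N_j})^{2p}\bigr),
$$
where the sums are now taken along orbits of $T$. By \eqref{eq:shadow} and Proposition~\ref{prop:moments}, we have $\E\alpha_j-M_j\to0$ and $\E\alpha_j^2\le\E\alpha_j^*\le C$. Hence $\E|\alpha_j-\alpha_{j-1}|\ge c_3/3$ for large $j$. By the inequalities of Paley--Zygmund and Markov, there are $c_4,C_4>0$ such that, for all large $j$, the event
\begin{equation}\label{eq:event}
|\alpha_j-\alpha_{j-1}|\ge c_3/6\quad\text{and}\quad\alpha_j^*+\alpha_{j-1}^*\le C_4
\end{equation}
has probability at least $c_4$. So with probability at least $c_4$ it occurs for infinitely many $j$. Fix an outcome for which this happens and for which the conclusion of Theorem~\ref{thm:mixing} holds.

Item \ref{A:mix} holds by this choice, and \ref{A:ent} is part of Proposition~\ref{prop:conv}. The sequence $\alpha_j$ does not converge, so Lemma~\ref{lem:cumulants} gives \ref{A:nomix}.

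By \ref{A:mix}, the correlations of $f$ are summable, so $\mu((S_nf)^2)/n$ has a limit $\sigma_f^2$. Among the $j$ which satisfy \eqref{eq:event}, pass to a subsequence along which the laws of the normalised sums converge weakly, both at the times $N_j$ and at the times $N_{j-1}$. Their moments of order $2p$ are bounded, so all moments of order at most $p$ pass to the limit. The two limit laws are thus centred and have the same variance $\sigma_f^2$, but their moments of order $p$ differ. They are distinct, and at most one of them is Gaussian. This proves \ref{A:clt}.
\end{proof}

\end{document}
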